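\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\bS{\mathbb S}
\def\cA{\mathcal A}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\eps{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\sd}{sd}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[]{Nonlinear eigenvalues of Montgomery operators in every dimension:
completeness, Weyl law and second microlocalization}
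\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quadratic pencil $-\Delta+(P(x)-\lambda)^2$ on $\R^d$, where $P$ is a
real elliptic polynomial of degree $m\geq2$. Helffer, Robert and Wang conjectured
that it has an eigenvalue in every dimension, and proved this for even $d$. We prove
the conjecture, and show that the generalized eigenfunctions are complete in
$L^2(\R^d)$. We then establish an exact trace formula and a Weyl law: the eigenvalues
accumulate along two conjugate rays, and their counting function is asymptotic to an
explicit multiple of $r^{d(m+1)/m}$. Finally, for homogeneous $P$, we determine the
total angular deviation of the eigenvalues from these rays. This quantity is
invisible at the first microlocal scale. We compute it by blowing up the cone on
which the symbol vanishes, adapting a strategy used by Benedetto on the Engel group.
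\end{abstract}

\keywords{Nonlinear eigenvalue problems, Montgomery operators, Weyl law,
Second microlocalization, Analytic hypoellipticity}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Montgomery operators and their nonlinear eigenvalues}
Let $d\geq1$ and let $P=P_m+\dots+P_0$ be a real polynomial on $\R^d$, decomposed into
homogeneous parts. Throughout the paper we assume that
\begin{equation}\label{eq:H}
 m\geq2,\qquad P_m(x)>0\quad\text{for }x\neq0 .
\end{equation}
For $d\geq 2$ this covers, up to a sign, all real elliptic polynomials of degree at
least two. We consider the operators
\[
 L(\lambda)=-\Delta+(P(x)-\lambda)^2,\qquad\lambda\in\C .
\]
A number $\lambda$ is a (nonlinear) \emph{eigenvalue} if $L(\lambda)u=0$ for some
nonzero $u$ in the form domain. We denote by $(\lambda_j)$ the eigenvalues, repeated
according to algebraic multiplicity (see Section \ref{subsect:setting}), and we set
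$N(r)=\#\{j:|\lambda_j|\leq r\}$. No eigenvalue is real, since $L(\lambda)$ is positive
for real $\lambda$. It is not clear a priori that there is any eigenvalue at all.

\subsubsection*{SubRiemannian origin}
When $P$ is homogeneous, a partial Fourier transform and a dilation reduce the
subLaplacian
\begin{equation}\label{eq:sublap}
 \Delta_P=\Delta_x+(\partial_y-P(x)\partial_z)^2\quad\text{on }\R^d_x\times\R_y\times\R_z
\end{equation}
to the family $L(\lambda)$. The parameter $\lambda$ is dual to the coordinate $y$ along
the singular curve $\{x=0,\ z=0\}$. For $d=1$ and $P=x^2/2$ one finds the Montgomery
operators \cite{Mon}, which are also the Fourier transform of the subLaplacian of the
Engel group. Real values of $\lambda$ govern propagation along the singular curve
\cite{Ben}. Complex eigenvalues describe modes which decay along it, and they are the
classical obstruction to analytic hypoellipticity \cite{Hel,PR,Chr}.

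\subsubsection*{Notation}
We write $\jb{x}=(1+|x|^2)^{1/2}$, we take $\arg\lambda\in(-\pi,\pi]$, and we put
\[
 \kappa=\frac{m+1}{m},\qquad \rho=d\kappa,\qquad \sigma=\frac{(d-1)\kappa}{2},\qquad
 \theta_0=\frac{\pi}{2(m+1)},\qquad \phi=m\theta_0=\frac\pi2-\theta_0 .
\]
The half-lines $e^{\pm i\phi}\R_{>0}$ are called the \emph{critical rays}.

\subsection{The conjecture of Helffer, Robert and Wang}
In dimension one, Pham The Lai and Robert \cite{PR} proved existence and completeness
of generalized eigenfunctions for even powers of $x$. Christ \cite{Chr} obtained
eigenvalues for all powers $m\geq2$, and Yu \cite{Yu} studied their asymptotics.
Chanillo, Helffer and Laptev \cite{CHL} used trace inequalities to reach $d=2$,
$m\geq4$ and $d=3$, $m\geq6$. Helffer, Robert and Wang \cite{HRW} treated all even
dimensions by a semiclassical trace computation, and conjectured that eigenvalues
exist in every dimension.

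In odd dimension the leading coefficient of their expansion vanishes. Aboud and
Robert \cite{AR} computed further coefficients, settled additional cases in low odd
dimension, and gave bounds on $N(r)$. To our knowledge the conjecture has remained open
for general odd $d$, and neither completeness nor an asymptotic formula for $N(r)$ was
known for general $P$ in any dimension $d\geq2$. Our first result settles the
conjecture.

\begin{theorem}\label{thm:complete}
Let $d\geq1$ and let $P$ satisfy \eqref{eq:H}. Then $L$ has infinitely many
eigenvalues, and its generalized eigenfunctions span a dense subspace of $L^2(\R^d)$.
\end{theorem}

\subsection{Trace formula and Weyl law}
The next result expresses the complex eigenvalues through the self-adjoint operators
$L(\lambda)$, $\lambda\in\R$. It is an analogue of the Poisson formula for scattering
resonances (see \cite{DZ}). For $\Delta_P$, the variable $k$ below is the distance
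travelled along the singular curve.

\begin{theorem}\label{thm:trace}
Under assumption \eqref{eq:H}, for every $k>0$,
\begin{equation}\label{eq:trace}
 \cT(k):=\sum_{\im\lambda_j>0}e^{ik\lambda_j}
 =\frac{k}{2\pi}\int_0^\infty\left(\int_\R e^{ik\lambda}\,
 \Tr e^{-tL(\lambda)}\,d\lambda\right)\frac{dt}{t}.
\end{equation}
\end{theorem}

Its behaviour as $k\to0$ gives the distribution of the eigenvalues.

\begin{theorem}\label{thm:weyl}
Under assumption \eqref{eq:H}, we have $|\arg\lambda_j|\to\phi$ as
$|\lambda_j|\to\infty$, and
\[
 N(r)\sim 2c_P\,r^{\rho}\quad(r\to\infty),\qquad
 c_P=(2\pi)^{-d}\,{\rm Vol}\{(x,\xi)\in\R^{2d}:|\xi|+P_m(x)\leq1\}.
\]
\end{theorem}

\begin{remark}
This explains the role of parity in \cite{HRW,AR}. In the sums
$\sum_j(\lambda_j+\mu)^{-p}$, $\mu\to+\infty$, the two critical rays contribute with
the phases $e^{\mp i\rho\phi}=e^{\mp i\pi d/2}$, which cancel when $d$ is odd. Formula
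\eqref{eq:trace} sees only one of the two rays.
\end{remark}

\subsection{Second microlocalization on the turning cone}
Suppose now that $P$ is homogeneous. We ask how far the eigenvalues are from the
critical rays. At the scale of the Weyl law this deviation is zero.

A similar situation occurs in the work of Benedetto \cite{Ben} on the Engel group.
There, first-order analysis confines the Schr\"odinger evolution to cones in phase
space and says nothing more. He blows up these cones at a second scale, and recovers
the missing information from an effective one-dimensional operator. We apply this idea
to the \emph{turning cone}
\[
 \{(x,\xi,\lambda):\ \xi=0,\ P(x)=\lambda\},
\]
which is the real zero set of the symbol of $L$. The second scale is
$|\xi|+|P-\lambda|\sim|\nabla P|^{1/2}$, and the effective operator is the harmonic
oscillator $-\partial_n^2+|\nabla P|^2n^2$ in the direction normal to $\{P=\lambda\}$.
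We carry out the blow-up on Brownian loops, in place of the pseudodifferential calculus
of \cite{Ben}. This lets us cancel the contribution of the first scale exactly.

\begin{theorem}\label{thm:defect}
Let $d\geq2$ and let $P=P_m$ satisfy \eqref{eq:H}. Then $|\arg\lambda_j|\geq\phi$ for
every $j$, and as $r\to\infty$,
\[
 \sum_{|\lambda_j|\leq r}\big(|\arg\lambda_j|-\phi\big)\sim
 \frac{\eta\big(\frac{d+1}{2}\big)}{(2\pi)^d}
 \left(\int_{\{P=1\}}|\nabla P|^{\frac{d-1}{2}}\,dS\right)\frac{r^\sigma}{\sigma},
\]
where $\eta(s)=\sum_{n\geq1}(-1)^{n+1}n^{-s}$.
\end{theorem}

Thus the mean deviation of the eigenvalues of modulus at most $r$ has exact order
$r^{-\kappa(d+1)/2}$.

\begin{remark}
The formal substitution $x\mapsto e^{i\theta_0}x$, $\lambda=e^{i\phi}\mu$ turns
$L(\lambda)u=0$ into the Klein--Gordon equation $(\mu-P)^2u=-\Delta u$. The density
$(2\pi)^{-d}\eta(\frac{d+1}2)|\nabla P|^{(d+1)/2}$ is the $d$-dimensional form of
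Schwinger's rate of pair creation for massless scalar particles \cite{Sch}, and path
integrals over loops are a standard way to derive that rate in physics. The proofs do
not rely on this interpretation.
\end{remark}

\subsection{Obstruction to Gevrey regularity}
By the classical construction of singular solutions from eigenfunctions
\cite{Hel,Chr,HRW}, Theorem \ref{thm:complete} has the following consequence, which was
the original motivation for the conjecture.

\begin{corollary}\label{cor:gevrey}
Let $d\geq1$ and let $P=P_m$ satisfy \eqref{eq:H}. The equation $\Delta_PU=0$ has a
smooth solution near the origin which is not of Gevrey class $G^s$ near the origin for
any $s<m+1$.
\end{corollary}

\subsection{Organization of the paper}
Section \ref{sect:prelim} contains the estimates for real $\lambda$ and the
linearization of the pencil. In Section \ref{sect:deform} we locate the eigenvalues by
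complex deformation and prove Theorem \ref{thm:complete}. Theorems \ref{thm:trace} and
\ref{thm:weyl} are proved in Section \ref{sect:trace}. Section \ref{sect:second} carries
out the analysis on the turning cone and ends with the proof of Corollary
\ref{cor:gevrey}.

\section{Preliminaries on the pencil}\label{sect:prelim}

\subsection{Functional setting}\label{subsect:setting}
Let $\cV=\{u\in H^1(\R^d):\jb{x}^mu\in L^2\}$ and let $\cV^*$ be its antidual. The
inclusion $\cV\subset L^2$ is compact. For real $\lambda$, $L(\lambda)$ is self-adjoint
with form domain $\cV$, and its lowest eigenvalue $E(\lambda)$ is positive and
continuous in $\lambda$. Hence $L(\lambda):\cV\to\cV^*$ is invertible for real
$\lambda$. Since $L(\lambda)-L(0)$ is compact from $\cV$ to $\cV^*$, we have a
holomorphic family of Fredholm operators of index zero. Its eigenvalues form a discrete
set, and $L(\lambda)^{-1}$ is meromorphic.

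A \emph{Jordan chain} at $\lambda_0$ is a sequence $u_0\neq0,u_1,\dots,u_l$ in $\cV$
such that $L(\lambda)\sum_i(\lambda-\lambda_0)^iu_i$ vanishes to order $l+1$ at
$\lambda_0$. Its elements are the \emph{generalized eigenfunctions}. In particular, the
coefficients of the polar part of $L(\lambda)^{-1}f$ are generalized eigenfunctions.

We use the usual algebraic multiplicity of a holomorphic Fredholm family \cite{GS}. It
is unchanged by invertible holomorphic factors and by adding an identity summand. For
a family $1-w\cA$ with $\cA$ compact, it is the algebraic multiplicity of $1/w$ as an
eigenvalue of $\cA$. Complex conjugation shows that the eigenvalues of $L$, with their
multiplicities, are symmetric about the real axis.

\subsection{Estimates on the real axis}

\begin{lemma}\label{lem:ground}
There is $c>0$ such that $E(\lambda)\geq c\jb{\lambda}^{1-1/m}$ for all $\lambda\in\R$.
\end{lemma}

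\begin{proof}
Let $Y=x/\jb{x}$ and $Q[u]=\|\nabla u\|^2+\|(P-\lambda)u\|^2$. For $u\in C_c^\infty$,
\[
 \int\big(Y\cdot\nabla P+(P-\lambda)\operatorname{div}Y\big)|u|^2
 =-2\re\int(P-\lambda)\bar u\,Y\cdot\nabla u\leq Q[u].
\]
The function $\operatorname{div}Y$ is bounded, and
$Y\cdot\nabla P\geq c\jb{x}^{m-1}-C$ by Euler's identity. Therefore
\[
 \int\big(c\jb{x}^{m-1}+(P-\lambda)^2\big)|u|^2\leq3Q[u]+C\|u\|^2 .
\]
At each point, either $|P-\lambda|\geq|\lambda|/2$ or $\jb{x}^m\geq c|\lambda|$. This
proves the estimate for large $|\lambda|$. For bounded $\lambda$ we use the positivity
and continuity of $E$.
\end{proof}

Let $(\omega_\tau)_{0\leq\tau\leq1}$ be the Brownian bridge in $\R^d$ from $0$ to $0$,
whose independent coordinates have covariance $2(\min(\tau,\tau')-\tau\tau')$. For
$t>0$ and $\lambda\in\R$, the Feynman--Kac formula \cite{Sim} reads
\begin{equation}\label{eq:FK}
 Z(t,\lambda):=\Tr e^{-tL(\lambda)}=(4\pi t)^{-d/2}\int_{\R^d}\E\exp\left(
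 -t\int_0^1\big(P(x+\sqrt t\,\omega_\tau)-\lambda\big)^2d\tau\right)dx .
\end{equation}
For a real function $f$ on $[0,1]$, we denote by $\av f$ its mean and by $\sd f$ its
standard deviation. Then $\int_0^1(f-\lambda)^2=(\lambda-\av f)^2+(\sd f)^2$. Taking
$f=P(x+\sqrt t\,\omega)$, we obtain
\begin{equation}\label{eq:gauss}
 Z(t,\lambda)=\int_\R e^{-t(\lambda-a)^2}\,dM_t(a),
\end{equation}
where the positive measure $M_t$ is the image of
$(4\pi t)^{-d/2}e^{-t(\sd f)^2}\,dx\,d\mathbb P(\omega)$ under the map $\av f$.

\begin{lemma}\label{lem:heat}
There are $A,C,c>0$ such that, for all $t>0$ and $\lambda\in\R$,
\begin{align}
 Z(t,\lambda)&\leq(4\pi t)^{-d/2}\int_{\R^d}e^{-t(P(x)-\lambda)^2}dx,\label{eq:GT}\\
 Z(t,\lambda)&\leq Ct^{-d/2}\big(\jb\lambda+t^{-1/2}\big)^{d/m}
 \exp\big(-ct\jb\lambda^{1-1/m}\big),\label{eq:Zbound}\\
 M_t(\R)&\leq Ct^{-A}e^{-ct}.\label{eq:mass}
\end{align}
\end{lemma}

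\begin{proof}
Jensen's inequality in the variable $\tau$ gives \eqref{eq:GT}. Since
$|P-\lambda|\geq c|x|^m$ when $|x|^m\geq C\jb\lambda$, the integral in \eqref{eq:GT} is
at most $C(\jb\lambda+t^{-1/2})^{d/m}$. We combine this with
$Z(t,\lambda)\leq e^{-tE(\lambda)/2}Z(t/2,\lambda)$ and Lemma \ref{lem:ground} to get
\eqref{eq:Zbound}. Finally, $M_t(\R)=\sqrt{t/\pi}\int_\R Z(t,\lambda)\,d\lambda$, so
\eqref{eq:mass} follows by integration.
\end{proof}

\subsection{Linearization}\label{subsect:lin}
Fix $\lambda\in\R$. Put $S=L(\lambda)^{-1/2}$, $B=S(P-\lambda)S$, and
\[
 \cA_\lambda=\begin{pmatrix}2B&S\\-S&0\end{pmatrix}\quad\text{on }L^2\oplus L^2 .
\]
We have $SL(\lambda+w)S=1-2wB+w^2S^2$, and hence
\begin{equation}\label{eq:lin}
 1-w\cA_\lambda=\begin{pmatrix}1&-wS\\0&1\end{pmatrix}
 \begin{pmatrix}SL(\lambda+w)S&0\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\wS&1\end{pmatrix}.
\end{equation}

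\begin{lemma}\label{lem:lin}
\begin{itemize}
\item[(i)] The operator $\cA_\lambda$ belongs to the Schatten class $\mathfrak S_p$ for
every $p>\rho$. Its nonzero eigenvalues, with multiplicity, are the numbers
$(\lambda_j-\lambda)^{-1}$.
\item[(ii)] We have $N(r)\leq Cr^\rho$ for all $r>0$.
\item[(iii)] Let $f,g\in L^2$. If $w\mapsto(L(w)^{-1}f,g)$ is entire, then it has finite
order.
\end{itemize}
\end{lemma}

\begin{proof}
For $r\geq1$, the operator $L(\lambda)$ has at most
$eZ(r^{-2},\lambda)\leq C_\lambda r^\rho$ eigenvalues below $r^2$. Since
$\|(P-\lambda)S\|\leq1$, the singular values of $\cA_\lambda$ satisfy
$s_n\leq C_\lambda n^{-1/\rho}$. Together with \eqref{eq:lin}, this gives (i).

Order the eigenvalues by increasing modulus. Weyl's inequality for $\cA_0$ gives
$|\lambda_n|^{-n}\leq s_1\cdots s_n\leq C^n(n!)^{-1/\rho}$, which proves (ii).

For (iii), take an integer $p>\rho$ and let $D(w)=\det_p(1-w\cA_0)$ be the regularized
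determinant. By Carleman's inequality \cite[XI.9]{DS}, both $D(w)$ and
$D(w)(1-w\cA_0)^{-1}$ are entire and $O(e^{C|w|^p})$. By \eqref{eq:lin}, our function is
then a quotient of two entire functions of finite order. Such a quotient, if entire,
has finite order \cite[Chapter I]{Lev}.
\end{proof}

\section{Complex deformations and completeness}\label{sect:deform}

We use complex dilations and distortions in the manner of Aguilar--Combes \cite{AC} and
Hunziker \cite{Hun}. The final step is the Phragm\'en--Lindel\"of argument of Keldysh
(see \cite{Mar}). It applies here because, on a dense set of vectors, the resolvent has
order of growth $\kappa$, independently of the dimension.

\subsection{The deformed operators}
Fix $\theta_1\in(0,\theta_0)$ and let $\Omega=\{w\in\C:|\re w|<1,\ |\im w|<\theta_1\}$.
Let $\delta\in(0,1)$ be a small constant, to be chosen in terms of $\theta_1$.

\begin{definition}
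A \emph{deformation} is a smooth map $\Omega\times\R^d\ni(w,x)\mapsto\Phi_w(x)\in\C^d$,
holomorphic in $w$ and real for real $w$, such that
\[
 |\Phi_w(x)-e^wx|+|\partial_w\Phi_w(x)-e^wx|\leq C,\qquad
 \|e^{-w}D\Phi_w(x)-I\|\leq\delta .
\]
\end{definition}

Put $J_w=\det D\Phi_w$ and $G_w=({}^tD\Phi_w\,D\Phi_w)^{-1}$. We define
$L_w(\lambda):\cV\to\cV^*$ by
\[
 (L_w(\lambda)u,v)=\int_{\R^d}\Big(G_w\nabla u\cdot\nabla\bar v
 +(P\circ\Phi_w-\lambda)^2u\bar v\Big)J_w\,dx .
\]
This operator is holomorphic in $w$. For real $w$, the map $\Phi_w$ is a diffeomorphism
of $\R^d$ and composition with it preserves $\cV$. By a change of variables,
\begin{equation}\label{eq:change}
 L(\lambda)u=f\quad\Longleftrightarrow\quad
 L_w(\lambda)(u\circ\Phi_w)=J_w\,f\circ\Phi_w\qquad(w\text{ real}).
\end{equation}
With $\theta=\im w$ and $e_w=e^{-i(d+m-1)\theta}$, we have
\begin{equation}\label{eq:phases}
\begin{aligned}
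 e_wJ_wG_w&=e^{(d-2)\re w}\,e^{-i(m+1)\theta}\,(I+O(\delta)),\\
 e_wJ_we^{2mw}&=e^{(d+2m)\re w}\,e^{i(m+1)\theta}\,(1+O(\delta)).
\end{aligned}
\end{equation}
Since $(m+1)\theta_1<\pi/2$, we can fix $\delta$ so that both expressions have real
part bounded below by a positive constant. As
$P\circ\Phi_w=e^{mw}P_m+O(\jb x^{m-1})$, it follows that
\begin{equation}\label{eq:garding}
 \re(e_wJ_wG_w\xi\cdot\bar\xi)\geq c|\xi|^2,\qquad
 \re\big(e_wJ_w(P\circ\Phi_w-\lambda)^2\big)\geq c\jb x^{2m}-C\jb\lambda^2 .
\end{equation}
Hence $L_w(\lambda)$ is Fredholm of index zero.

\begin{lemma}\label{lem:fredholm}
If $L_w(\lambda)$ is invertible for one $w\in\Omega$, then it is invertible for all $w$
outside a discrete subset of $\Omega$, it is invertible for all real $w\in\Omega$, and
$\lambda$ is not an eigenvalue.
\end{lemma}

\begin{proof}
The first claim is the analytic Fredholm theorem. It gives invertibility for some real
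$w$, and the other two claims follow from \eqref{eq:change}.
\end{proof}

\subsection{Location of the eigenvalues}

\subsubsection{Between the critical rays}
Here we need a deformation on which $P$ has constant argument near infinity. For
$n\in\bS^{d-1}$ and small $\zeta\in\C$, the implicit function theorem solves
\[
 \sum_{j=0}^m\zeta^{m-j}(1+\gamma)^jP_j(n)=P_m(n)
\]
by a function $\gamma(\zeta,n)=O(\zeta)$ which is holomorphic in $\zeta$, smooth in $n$,
and real for real $\zeta$. Let $\chi$ be a smooth real function equal to $0$ for
$|x|\leq1$ and to $1$ for $|x|\geq2$. We set
\begin{equation}\label{eq:adapted}
 \Phi_w(x)=e^w\Big(1+\chi(x/R)\,\gamma\big(e^{-w}/|x|,\,x/|x|\big)\Big)x .
\end{equation}
Then $e^{-w}D\Phi_w-I=O(1/R)$, so \eqref{eq:adapted} is a deformation once $R$ is fixed
large enough. By construction, $P\circ\Phi_w=e^{mw}P_m$ for $|x|\geq2R$.

\begin{lemma}\label{lem:inner}
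Consider the deformation \eqref{eq:adapted}. There are $\mu_0,C$ such that, for
$|\theta|<\theta_1$ and $\mu>\mu_0$, the operator $L_{i\theta}(e^{im\theta}\mu)$ is
invertible and its inverse has norm at most $C$ on $L^2$. If $P$ is homogeneous, one can
take $\mu_0=0$.
\end{lemma}

\begin{proof}
Let $\lambda=e^{im\theta}\mu$. For $|x|\geq2R$ we have
$(P\circ\Phi_{i\theta}-\lambda)^2=e^{2im\theta}(P_m-\mu)^2$. For $|x|\leq 2R$ and large
$\mu$, the same identity holds up to a factor $1+O(1/\mu)$. If $P$ is homogeneous, then
$\gamma=0$ and the identity is exact everywhere. By \eqref{eq:phases} and Lemma
\ref{lem:ground} applied to $P_m$,
\[
 \re\big[e_{i\theta}(L_{i\theta}(\lambda)u,u)\big]
 \geq c\big(\|\nabla u\|^2+\|(P_m-\mu)u\|^2\big)\geq c'\|u\|^2 .
\]
The operator has index zero, so the lemma follows.
\end{proof}

\subsubsection{Outside the critical rays}

\begin{lemma}\label{lem:outer}
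Consider the deformation $\Phi_w(x)=e^wx$. There is $C_0$, depending only on $P$, with
the following property. Suppose that $0\leq\theta<\theta_0$, $|\lambda|\geq1$, and
\[
 \cos((m+1)\theta)\geq\eps,\qquad\re(e^{i\theta}\lambda)\leq-\eps|\lambda|,\qquad
 \eps\geq C_0|\lambda|^{-1/m}.
\]
Then $L_{i\theta}(\lambda)$ is invertible and its inverse has norm at most $2$ on $L^2$.
\end{lemma}

\begin{proof}
We have $L_{i\theta}(\lambda)=e^{i(d-2)\theta}(-\Delta+W^2)$, where
$W(x)=e^{i\theta}(P(e^{i\theta}x)-\lambda)$. Let $\Lambda=P_m+|\lambda|$. Since
$\jb x^{m-1}\leq C|\lambda|^{-1/m}\Lambda$, we have
\[
 \re W\geq\big(\eps-C_1|\lambda|^{-1/m}\big)\Lambda,\qquad
 |\nabla W|\leq C_1|\lambda|^{-1/m}\Lambda .
\]
For $C_0\geq\max(2,2C_1)$ this gives $\re W\geq\max(1,|\nabla W|)$.

Let $u\in\cV$ satisfy $(-\Delta+W^2)u=f\in L^2$. We test this equation against
$u/\overline W\in\cV$ and take the real part:
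\[
 \|f\|\,\|u\|\geq\int\frac{\re W}{|W|^2}\big(|\nabla u|^2+|W|^2|u|^2\big)
 -\int\frac{|\nabla W|}{|W|^2}|\nabla u||u|
 \geq\frac12\int\re W\,|u|^2\geq\frac12\|u\|^2 .\qedhere
\]
\end{proof}

Suppose that $\arg\lambda=\phi+\beta$ with $0<\beta\leq\pi-\phi$. The choice
\begin{equation}\label{eq:choice}
 \theta=\theta_0-\tfrac12\min(\beta,\theta_0)
\end{equation}
satisfies the first two conditions of Lemma \ref{lem:outer} with $\eps=c\beta$, where
$c>0$ depends only on $m$. Since $\theta_1<\theta_0$ is arbitrary, the three lemmas above
and conjugation symmetry give the following statement.

\begin{proposition}\label{prop:location}
We have $|\arg\lambda_j|\leq\phi+C|\lambda_j|^{-1/m}$ for all $j$. For every $\eps>0$,
only finitely many eigenvalues satisfy $|\arg\lambda_j|\leq\phi-\eps$. If $P$ is
homogeneous, then $|\arg\lambda_j|\geq\phi$ for all $j$.
\end{proposition}

As no eigenvalue is real, we obtain in particular
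\begin{equation}\label{eq:sector}
 |\im\lambda_j|\geq c|\lambda_j|\quad\text{for all }j .
\end{equation}

\subsection{Proof of Theorem \ref{thm:complete}}
Let $\mathcal H$ be the space of functions $p(x)e^{-x\cdot x}$ with $p$ a polynomial. It
is dense in $L^2$.

\begin{lemma}\label{lem:growth}
Let $f\in\mathcal H$. On every non-critical ray from the origin, we have
$\|L(\lambda)^{-1}f\|\leq e^{C|\lambda|^\kappa}$ for large $|\lambda|$, where $C$ depends
on $f$ and on the ray.
\end{lemma}

\begin{proof}
By symmetry, we may assume that the ray lies in the closed upper half-plane. Lemma
\ref{lem:inner}, or Lemma \ref{lem:outer} with \eqref{eq:choice}, provides a deformation
and an angle $\theta\in[0,\theta_1)$ such that $L_{i\theta}(\lambda)^{-1}$ is uniformly
bounded on $L^2$ for large $\lambda$ on the ray. Fix such a $\lambda$. By Lemma
\ref{lem:fredholm}, $L_w(\lambda)$ is invertible outside a discrete set
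$\Sigma\subset\Omega$, which contains neither $i\theta$ nor any real point.

Put $f_w=J_w\,f\circ\Phi_w$. Since $2\theta_0<\pi/2$, the function $\jb x^2f_w$ is
bounded and holomorphic in $w\in\Omega$ with values in $L^2$. Let
$u_w=L_w(\lambda)^{-1}f_w$, which is holomorphic on $\Omega\setminus\Sigma$ with values in
$\cV$. For real $w$, \eqref{eq:change} gives $u_w=u\circ\Phi_w$ with
$u=L(\lambda)^{-1}f$. By the chain rule and analytic continuation,
\begin{equation}\label{eq:transport}
 \partial_wu_w=Y_w\cdot\nabla u_w\quad\text{on }\Omega\setminus\Sigma,\qquad
 Y_w=(D\Phi_w)^{-1}\partial_w\Phi_w=O(\jb x).
\end{equation}

We test the equation for $u_w$ against $\chi_n^2u_w$, where $\chi_n=\min(\jb x,n)$. By
\eqref{eq:garding},
\[
 c\|\chi_n\nabla u_w\|^2\leq\int\chi_n^2\big(C\jb\lambda^2-c\jb x^{2m}\big)|u_w|^2
 +C\|\chi_n\nabla u_w\|\,\|u_w\|+C\|u_w\| .
\]
The weight in the integral is at most $C\jb\lambda^{2+2/m}=C\jb\lambda^{2\kappa}$. We let
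$n\to\infty$ and use \eqref{eq:transport} to obtain
\[
 \|\partial_wu_w\|\leq C\|\jb x\nabla u_w\|\leq C\jb\lambda^\kappa\big(\|u_w\|+1\big),
\]
with $C$ independent of $w$ and $\lambda$. Now apply Gr\"onwall's lemma along a path of
length at most $1$ from $i\theta$ to $0$ in $\Omega\setminus\Sigma$. Since
$\|u_{i\theta}\|\leq C$ and $\|u\|\leq C\|u_0\|$, the lemma follows.
\end{proof}

Let $g\in L^2$ be orthogonal to all generalized eigenfunctions, and let
$f\in\mathcal H$. The function $F(\lambda)=(L(\lambda)^{-1}f,g)$ has no poles. By Lemma
\ref{lem:lin}, it is entire of finite order $p$.

We divide the plane by non-critical rays into finitely many sectors of opening less than
$\pi/(p+2)$. In a sector with bisector $e^{i\vartheta}\R_{>0}$, the function
$F(\lambda)\exp(-K(e^{-i\vartheta}\lambda)^\kappa)$ is bounded on both sides for large
$K$, by Lemma \ref{lem:growth}. The Phragm\'en--Lindel\"of principle shows that it is
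bounded in the sector. Thus $F$ has order at most $\kappa\leq3/2$.

By Lemma \ref{lem:ground}, $F$ tends to $0$ at both ends of the real axis. By Lemma
\ref{lem:outer} with $\theta=0$ and by symmetry, it is bounded on the rays
$\arg\lambda=\pm3\pi/5$. These four rays cut the plane into sectors of opening at most
$3\pi/5<\pi/\kappa$. A second application of the Phragm\'en--Lindel\"of principle shows
that $F$ is bounded, hence identically zero.

In particular $g$ is orthogonal to $L(0)^{-1}\mathcal H$, which is dense, so $g=0$. This
proves completeness. Each eigenvalue contributes a finite-dimensional space of
generalized eigenfunctions, so there are infinitely many eigenvalues. \qed

\section{Trace formula and Weyl law}\label{sect:trace}

\subsection{Sums of negative powers}

\begin{proposition}\label{prop:moments}
For every integer $p\geq0$,
\begin{equation}\label{eq:derivative}
 |\partial_\lambda^pZ(t,\lambda)|\leq C_p\,t^{(p-d)/2}
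 \big(\jb\lambda+t^{-1/2}\big)^{d/m}e^{-ct}\qquad(t>0,\ \lambda\in\R).
\end{equation}
If $p>\rho$, then for every $\lambda\in\R$,
\begin{equation}\label{eq:moments}
 (p-1)!\sum_j(\lambda_j-\lambda)^{-p}
 =\int_0^\infty\partial_\lambda^pZ(t,\lambda)\,\frac{dt}t .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\lambda\in\R$. Let $\Pi_n$ be the projector onto the first $n$ eigenfunctions of the
self-adjoint operator $L(\lambda)$. For $z\in\C$, let $L^n(z)$ be the compression of
$L(z)$ to the range of $\Pi_n$, and put $Z_n(t,z)=\Tr e^{-tL^n(z)}$. The union of these
ranges is dense in $\cV$. By the min-max principle, $Z_n(t,z)$ increases to $Z(t,z)$ for
real $z$.

Every square matrix $X$ satisfies $|\Tr e^{-X}|\leq\Tr e^{-\re X}$, where
$\re X=(X+X^*)/2$. To see this, triangularize $X$ in an orthonormal basis and apply
Jensen's inequality to the diagonal entries of $\re X$. Since
$\re L^n(z)=L^n(\re z)-(\im z)^2$, we get
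\[
 |Z_n(t,z)|\leq e^{t(\im z)^2}Z(t,\re z).
\]
By Vitali's theorem, $Z_n(t,\cdot)$ converges locally uniformly to an entire extension of
$Z(t,\cdot)$. Cauchy's inequality on the circle $|z-\lambda|=t^{-1/2}$ and
\eqref{eq:Zbound} now give \eqref{eq:derivative}, both for $Z$ and, uniformly in $n$,
for $Z_n$.

Let $\cA^n$ be the compression of $\cA_\lambda$ by $\Pi_n\oplus\Pi_n$. As $\Pi_n$
commutes with $S$, the compressed form of \eqref{eq:lin} gives, for real $w$,
\[
 \log\det L^n(\lambda)+\log\det(1-w\cA^n)=\log\det L^n(\lambda+w)
 =\int_0^\infty\big(ne^{-t}-Z_n(t,\lambda+w)\big)\frac{dt}t .
\]
Differentiating $p$ times at $w=0$, we find
\[
 (p-1)!\,\Tr(\cA^n)^p=\int_0^\infty\partial_z^pZ_n(t,\lambda)\,\frac{dt}t .
\]
We let $n\to\infty$. On the left, $\cA^n\to\cA_\lambda$ in $\mathfrak S_p$, and Lidskii's
theorem identifies the limit. On the right, dominated convergence applies, because the
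bound \eqref{eq:derivative} is $O(t^{(p-\rho)/2})$ as $t\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trace}}
Take an integer $p>\max(\rho,2A)+1$. We compute the Fourier transform of both sides of
\eqref{eq:moments}.

On the left, $\sum_j\int|\lambda_j-\lambda|^{-p}d\lambda\leq
C\sum_j|\im\lambda_j|^{1-p}$ is finite by \eqref{eq:sector} and Lemma \ref{lem:lin}. For
$k>0$, the residue theorem gives
\[
 (p-1)!\int_\R e^{ik\lambda}(\lambda_j-\lambda)^{-p}\,d\lambda=
 \begin{cases}2\pi(-i)^pk^{p-1}e^{ik\lambda_j}&\text{if }\im\lambda_j>0,\\
 0&\text{if }\im\lambda_j<0.\end{cases}
\]
On the right, \eqref{eq:gauss} gives
$\int|\partial_\lambda^pZ|\,d\lambda\leq Ct^{(p-1)/2}M_t(\R)$, which is integrable for
$dt/t$ by \eqref{eq:mass}. We may therefore exchange the integrals and integrate by
parts in $\lambda$, which produces the factor $(-ik)^p$. This proves \eqref{eq:trace}.
\qed

\medskip
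Inserting \eqref{eq:gauss} in \eqref{eq:trace}, we obtain the absolutely convergent
representation
\begin{equation}\label{eq:loops}
 \cT(k)=\frac{k}{2\sqrt\pi}\int_0^\infty t^{-3/2}e^{-k^2/4t}
 \int_\R e^{ika}\,dM_t(a)\,dt .
\end{equation}

\subsection{Proof of Theorem \ref{thm:weyl}}
The statement on the arguments is contained in Proposition \ref{prop:location}.

\subsubsection{The semiclassical limit of the trace}
For $r\geq1$, put $Z^r(t,z)=r^{-\rho}Z(t/r^2,rz)$, $P^r(x)=r^{-1}P(r^{1/m}x)$ and
$\hbar=r^{-\kappa}$. By \eqref{eq:FK},
\[
 Z^r(t,z)=(4\pi t)^{-d/2}\int\E\exp\left(-t\int_0^1
 \big(P^r(x+\hbar\sqrt t\,\omega_\tau)-z\big)^2d\tau\right)dx .
\]
We use Fatou's lemma for the lower limit, and \eqref{eq:GT} with dominated convergence
for the upper limit. This gives
\[
 \lim_{r\to\infty}Z^r(t,z)=Z^\infty(t,z):=(4\pi t)^{-d/2}\int e^{-t(P_m(x)-z)^2}dx .
\]
Moreover, by \eqref{eq:derivative}, uniformly in $r\geq1$,
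\begin{equation}\label{eq:scaled}
 |\partial_z^pZ^r(t,z)|\leq C_p\,t^{(p-d)/2}\big(\jb z+t^{-1/2}\big)^{d/m}.
\end{equation}

Let $g\in C_c^\infty(0,\infty)$ and $\psi(z)=\int g(k)e^{ikz}dk$. Theorem
\ref{thm:trace} gives
\begin{equation}\label{eq:tested}
 \int\frac{g(k)}{k}\,r^{-\rho}\cT(k/r)\,dk
 =\frac1{2\pi}\int_0^\infty\left(\int_\R\psi(z)Z^r(t,z)\,dz\right)\frac{dt}t .
\end{equation}
For $t\geq1$, the inner integral is $O(t^{-d/2})$ by \eqref{eq:scaled} with $p=0$. For
$t\leq1$, we write $\psi$ as the $p$-th derivative of a Schwartz function, with $p>\rho$,
and integrate by parts to get $O(t^{(p-\rho)/2})$. So we can pass to the limit in
\eqref{eq:tested}.

It remains to compute this limit. The image of Lebesgue measure under $P_m$ is a multiple
of $a_+^{d/m-1}da$. On $k>0$, its Fourier transform equals
$e^{i\pi d/2m}k^{-d/m}\int e^{-P_m}dx$. The subordination formula gives
\[
 \frac{k}{2\sqrt\pi}\int_0^\infty t^{-3/2}e^{-k^2/4t}(4\pi t)^{-d/2}dt
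 =(2\pi)^{-d}k^{-d}\int_{\R^d}e^{-|\xi|}d\xi .
\]
Finally, $(2\pi)^{-d}\iint e^{-|\xi|-P_m(x)}dx\,d\xi=c_P\Gamma(\rho+1)$ by homogeneity,
and $\pi d/2m=\rho\theta_0$. We conclude that
\begin{equation}\label{eq:limit}
 r^{-\rho}\cT(k/r)\longrightarrow c_P\,\Gamma(\rho+1)\,(e^{-i\theta_0}k)^{-\rho}
 \quad\text{in }\mathcal D'(0,\infty).
\end{equation}

\subsubsection{The limit of the counting measures}
Let $n_r=r^{-\rho}\sum_{\im\lambda_j>0}\delta_{\lambda_j/r}$. By Lemma \ref{lem:lin} and
\eqref{eq:sector}, $n_r(\{|z|\leq R\})\leq CR^\rho$ for all $R>0$, and $n_r$ is supported
in $\{\im z\geq c|z|\}$. Hence every sequence $r\to\infty$ has a subsequence along which
$n_r$ converges vaguely, and along which $\int e^{ikz}dn_r(z)=r^{-\rho}\cT(k/r)$ converges
locally uniformly in $k>0$ to the corresponding integral of the limit.

By Proposition \ref{prop:location}, the limit is the image under $a\mapsto e^{i\phi}a$ of
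a measure $n$ on $[0,\infty)$. Since $ie^{i\phi}=-e^{-i\theta_0}$, \eqref{eq:limit} says
that
\[
 \int_0^\infty e^{-\zeta a}\,dn(a)=c_P\,\Gamma(\rho+1)\,\zeta^{-\rho}
\]
for $\zeta\in e^{-i\theta_0}\R_{>0}$. By analyticity this holds for $\re\zeta>0$, so
$dn=c_P\rho\,a^{\rho-1}da$. The limit does not depend on the subsequence and has no
atoms. Therefore $r^{-\rho}N(r)=2n_r(\{|z|\leq1\})\to2c_P$. \qed

\section{Second microlocalization on the turning cone}\label{sect:second}

In Sections \ref{subsect:cancel}--\ref{subsect:tauber} we assume that $P=P_m$ and
$d\geq2$. The symbol $\sum^+$ denotes a sum over the eigenvalues with $\im\lambda_j>0$.
For these we put $\beta_j=\arg\lambda_j-\phi$. By Proposition \ref{prop:location},
\begin{equation}\label{eq:beta}
 0\leq\beta_j\leq C|\lambda_j|^{-1/m}.
\end{equation}
We study the function
\[
 \Theta(s)={\sum}^+|\lambda_j|^{-s}\,\frac{\sin(s\beta_j)}{s},\qquad\re s>\rho,
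\]
and we use the abbreviations
\[
 \nu=\frac s{m+1},\qquad s'=s-\nu=\frac s\kappa,\qquad q=\frac{s+\nu+1}2 .
\]

\subsection{Cancellation of the first scale}\label{subsect:cancel}
To a point $y\in\R^d$ and a loop $\omega$ we associate
\[
 a=\av P(y+\omega)\geq0,\qquad b=\sd P(y+\omega),\qquad\alpha=a+\sqrt{a^2+b^2}.
\]
The ratio $b/\alpha\leq1$ will be the small parameter of the second scale. For $\re s>0$
and $0\leq\eps\leq1$, let
\[
 K_s(\eps)=\frac1{2\pi i}\int_{\re\zeta=1/2}
 \zeta^{\nu-1}(\zeta+\eps)^{-q}(1-\zeta)^{-q}\,d\zeta .
\]
The integrand is $O(|\zeta|^{-\re s-2})$. Hence $K_s(\eps)$ is holomorphic in $s$, and it
is bounded and Lipschitz in $\eps$, locally uniformly in $s$. Cauchy's beta integral gives
\begin{equation}\label{eq:K0}
 K_s(0)=\frac{\Gamma(s+1)}{\Gamma(q)\,\Gamma\big(\frac{s'+3}2\big)} .
\end{equation}

\begin{proposition}\label{prop:exact}
For all sufficiently large real $s$,
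\begin{equation}\label{eq:exact}
 \Theta(s)=\frac{2^s\sqrt\pi\,\Gamma(q)}{(4\pi)^{d/2}(m+1)\Gamma(s+1)}
 \int_{\R^d}\E[I_s]\,dy,\qquad
 I_s=\alpha^{-s-1}\,b^{s'+1}\,K_s(b^2/\alpha^2).
\end{equation}
\end{proposition}

\begin{proof}
By homogeneity, the substitution $x=\sqrt t\,y$ in the definition of $M_t$ gives
\[
 \int_\R e^{ika'}dM_t(a')=(4\pi)^{-d/2}\int_{\R^d}
 \E\big[\exp\big(ikt^{m/2}a-t^{m+1}b^2\big)\big]dy .
\]
We multiply \eqref{eq:loops} by $k^{s-1}$ and integrate over $k>0$. For
$s>\max(\rho,2A)$, all sums and integrals converge absolutely, by \eqref{eq:sector} and
\eqref{eq:mass}. In particular $b>0$ almost everywhere. The left-hand side becomes
\[
 \Gamma(s){\sum}^+(-i\lambda_j)^{-s}
 =\Gamma(s)\,e^{i\pi\nu/2}\,{\sum}^+|\lambda_j|^{-s}e^{-is\beta_j}.
\]
On the right-hand side we set $k=2\sqrt t\,u$ and $t^{(m+1)/2}=uv$. The exponent becomes
$-u^2(1-2iav+b^2v^2)$, and the integration in $u$ gives
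\[
 \frac{2^s\,\Gamma(q)}{(4\pi)^{d/2}\sqrt\pi\,(m+1)}\int_{\R^d}
 \E\left[\int_0^\infty v^{\nu-1}(1-2iav+b^2v^2)^{-q}\,dv\right]dy .
\]

We multiply both sides by $-e^{-i\pi\nu/2}$ and take imaginary parts. The left-hand side
is then $\Gamma(s+1)\Theta(s)$. With $\xi=-iv$, the inner integral on the right is
replaced by
\[
 \frac1{2i}\int_{-i\infty}^{i\infty}\xi^{\nu-1}(1+\alpha\xi)^{-q}
 \big(1-b^2\xi/\alpha\big)^{-q}\,d\xi,
\]
since $1+2a\xi-b^2\xi^2=(1+\alpha\xi)(1-b^2\xi/\alpha)$.

The integrand varies at the two scales $\xi\sim1/\alpha$ and $\xi\sim\alpha/b^2$. It is
holomorphic for $0<\re\xi<\alpha/b^2$, so we can move the contour to
$\re\xi=\alpha/(2b^2)$, which removes the first scale. The blow-up
$\xi=\alpha\zeta/b^2$ then turns the last expression into $\pi I_s$.
\end{proof}

\subsection{The effective harmonic oscillator}
Let $X$ be the standard deviation, in the variable $\tau$, of one coordinate of $\omega$.
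We apply the Feynman--Kac formula at time $1$ to $-\partial_n^2+z^2n^2$, whose eigenvalues
are $(2j+1)z$, $j\geq0$. This gives $\E[e^{-z^2X^2}]=z/\sinh z$. Expanding in partial
fractions and inverting the Laplace transform, we find
$\mathbb P(X^2>x)=2\sum_{n\geq1}(-1)^{n+1}e^{-\pi^2n^2x}$. Therefore
\begin{equation}\label{eq:Xmoments}
 \E[X^l]=2\,\Gamma(1+l/2)\,\pi^{-l}\,\eta(l)\qquad(l>1).
\end{equation}

\begin{proposition}\label{prop:pole}
The function $\Theta$ extends meromorphically to $\re s>\sigma-\kappa/2$. Its only pole
there is a simple pole at $s=\sigma$, with residue
\[
 c_*=\frac{\eta\big(\frac{d+1}2\big)}{2(2\pi)^d}
 \int_{\{P=1\}}|\nabla P|^{\frac{d-1}2}\,dS .
\]
\end{proposition}

\begin{proof}
The half-plane in question is $\re s'>(d-2)/2$, so $\re s'>0$ on it. All the estimates
below are locally uniform in $s$. Let $\Lambda=\sup_\tau|\omega_\tau|$, which has moments
of all orders. For $y\neq0$ we introduce the linearized quantities
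\[
 b_0=\sd(\nabla P(y)\cdot\omega),\qquad I_s^0=(2P(y))^{-s-1}\,b_0^{s'+1}\,K_s(0).
\]
The variable $b_0$ has the same law as $|\nabla P(y)|X$. The function $I_s^0$ is
homogeneous in $y$ of degree $-m(s+1)+(m-1)(s'+1)=-2s'-1$.

\emph{Small loops.} Let $\mathcal G=\{(y,\omega):|y|\geq1,\ \Lambda\leq|y|/2\}$. On
$\mathcal G$, $\alpha$ is comparable to $|y|^m$, and Taylor's formula gives
\[
 \alpha=2P(y)+O(\Lambda|y|^{m-1}),\qquad b+b_0=O(\Lambda|y|^{m-1}),\qquad
 b-b_0=O(\Lambda^2|y|^{m-2}).
\]
Since $\re s'>0$, we have
$|b^{s'+1}-b_0^{s'+1}|\leq|s'+1|\max(b,b_0)^{\re s'}|b-b_0|$. Using also the Lipschitz
bound on $K_s$, we obtain
\[
 |I_s-I_s^0|\leq C\Lambda^{\re s'+2}\,|y|^{-2\re s'-2}\quad\text{on }\mathcal G .
\]
This is integrable for $dy\,d\mathbb P$, because $2\re s'+2>d$.

\emph{The remaining loops.} The complement of $\mathcal G$ has finite measure. On its part
where $|y|\geq1$, the function $I_s^0=O(\Lambda^{\re s'+1})$ is integrable. Moreover,
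since $b\leq\alpha$, for every $l\geq\re\nu$ we have
\[
 |I_s|\leq C\alpha^{-\re\nu}\leq C\big(1+(a^2+b^2)^{-l/2}\big).
\]
The function $(a^2+b^2)^{-l/2}$ is integrable on the whole space for large $l$. Indeed,
\[
 (4\pi)^{-d/2}\int\E\big[e^{-t^{m+1}(a^2+b^2)}\big]dy=Z(t,0),
\]
and by \eqref{eq:Zbound} we may integrate this against $t^{(m+1)l/2}\,dt/t$.

\emph{The main term.} It follows that $\int\E[I_s]\,dy$ converges for $\re s>\sigma$. Up
to a function holomorphic for $\re s>\sigma-\kappa/2$, it is equal to
\[
 \int_{|y|\geq1}\E[I_s^0]\,dy=\frac{K_s(0)\,\E[X^{s'+1}]}{2s'+1-d}
 \int_{\bS^{d-1}}(2P)^{-s-1}|\nabla P|^{s'+1}\,dS .
\]
Here $2s'+1-d=\frac{2m}{m+1}(s-\sigma)$. Together with \eqref{eq:exact}, this gives the
continuation.

To compute the residue, put $\ell=(d-1)/2$. A function $h$ which is homogeneous of degree
$-d$ satisfies $\int_{\bS^{d-1}}h\,dS=m\int_{\{P=1\}}h\,|\nabla P|^{-1}dS$. By
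\eqref{eq:exact} and \eqref{eq:K0}, the residue is thus
\[
 \frac{\sqrt\pi}{4\,(4\pi)^{d/2}}\;
 \frac{\E[X^{\ell+1}]}{\Gamma\big(\frac{\ell+3}2\big)}
 \int_{\{P=1\}}|\nabla P|^\ell\,dS .
\]
By \eqref{eq:Xmoments}, this equals $c_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:defect}}\label{subsect:tauber}
The inequality $|\arg\lambda_j|\geq\phi$ was proved in Proposition \ref{prop:location}.
We use two classical facts on Dirichlet series $D(s)=\sum_jc_jr_j^{-s}$ with $c_j\geq0$
and $r_j\to\infty$ (see \cite{Wid}).
\begin{itemize}
\item (Landau) A finite abscissa of convergence is a singular point of $D$.
\item (Wiener--Ikehara) Suppose that $D$ converges for $\re s>\sigma>0$ and that
$D(s)-c/(s-\sigma)$ extends continuously to $\re s\geq\sigma$. Then
$\sum_{r_j\leq r}c_j\sim cr^\sigma/\sigma$.
\end{itemize}

Let $D(s)=\sum^+\beta_j|\lambda_j|^{-s}$, and let $\sigma_0\leq\rho$ be its abscissa of
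convergence. By \eqref{eq:beta}, locally uniformly in $s$,
\[
 \left|\frac{\sin(s\beta_j)}s-\beta_j\right|\leq C\beta_j^3
 \leq C\beta_j|\lambda_j|^{-2/m}.
\]
Hence $\Theta-D$ extends holomorphically to $\re s>\sigma_0-2/m$. If we had
$\sigma_0>\sigma$, then $D$ would be holomorphic near $\sigma_0$ by Proposition
\ref{prop:pole}, contradicting Landau's theorem. So $\sigma_0\leq\sigma$, and
$D(s)-c_*/(s-\sigma)$ is holomorphic in a neighborhood of $\re s\geq\sigma$. The
Wiener--Ikehara theorem gives
\[
 \sum_{\im\lambda_j>0,\ |\lambda_j|\leq r}\beta_j\sim c_*\frac{r^\sigma}\sigma .
\]
The eigenvalues in the lower half-plane contribute the same amount. \qed

\subsection{Application: obstruction to Gevrey regularity}
We prove Corollary \ref{cor:gevrey}, now for any $d\geq1$. By Theorem
\ref{thm:complete}, there are $\lambda\in\C\setminus\R$ and $u\in\cV\setminus\{0\}$ with
$L(\lambda)u=0$. By standard elliptic estimates, $u$ is real analytic and belongs to the
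Schwartz class. The function
\[
 U(x,y,z)=\int_1^\infty e^{i\tau^{m+1}z+i\tau\lambda y-\tau}\,u(\tau x)\,d\tau
\]
is smooth for $|y|<1/|\im\lambda|$, and $\Delta_PU=0$ because $P$ is homogeneous. Choose a
multi-index $\gamma$ such that $\partial^\gamma u(0)\neq0$. Then, for all $n\geq1$,
\[
 |\partial_z^n\partial_x^\gamma U(0)|
 =|\partial^\gamma u(0)|\int_1^\infty\tau^{(m+1)n+|\gamma|}e^{-\tau}d\tau
 \geq c\,(n!)^{m+1}.
\]
So $U$ is not of class $G^s$ near the origin for any $s<m+1$. \qed

\end{document}
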